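\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{conv}{Convention}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}

\title[Moduli of bundles of large rank]{The limit shape of the Betti numbers of moduli spaces of vector bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a nonsingular projective complex curve of genus $g\ge 2$, and let $M(n,d)$ be the moduli space of semistable bundles of rank $n$ and degree $d$ on $C$. We determine the limit distribution of the (intersection) Betti numbers of $M(n,d)$ when $d$ is fixed and $n\to\infty$. They concentrate at distance of order $n^{5/4}$ from the middle degree. The limit is not Gaussian: for every $g$ and $d$ it is the law of the center of mass of the integrated super-Brownian excursion. We also find the exact asymptotics of the sum of the Betti numbers. The main step replaces the Harder--Narasimhan recursion in degree one by a system of $2g$ cubic $q$-difference equations with positive coefficients.
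\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Hausel and Rodriguez-Villegas \cite{HRV15} observed that the graphs of the Betti numbers of many moduli spaces of large dimension approach a continuous curve, and they raised the problem of identifying such limits. The Gaussian, Gumbel and Airy distributions occur among their examples. The Airy distribution had been found earlier by Reineke \cite{Re05} for noncommutative Hilbert schemes. More recently, Choi and Kiem \cite{CK26a,CK26b} proved that the Betti numbers of $\overline{\mathcal M}_{g,n}$ are asymptotically Gaussian as $n\to\infty$.

Here we solve this problem for the moduli space $M(n,d)$ of semistable bundles on a fixed curve, when $d$ is fixed and $n$ grows. This space is the component of the $\mathbb C^*$-fixed locus of the Higgs moduli space on which the Higgs field vanishes. For coprime $n,d$ its Betti numbers are determined by the recursion of Harder--Narasimhan and Atiyah--Bott \cite{HN75,AB83}, which was solved by Zagier \cite{Za96} and Laumon--Rapoport \cite{LR96}. Mozgovoy and Reineke \cite{MR15} computed the intersection cohomology in the remaining cases. The closest earlier work on all ranks at once is that of Boden and Nicas \cite{BN00}, who derived integral equations for the generating series of Lefschetz numbers of mapping classes on these spaces. To our knowledge, the limit distribution in large rank has not been determined before.

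The known formulas present two difficulties:
\begin{enumerate}[1.]
\item They are alternating sums of $2^{n-1}$ rational functions, each with a pole of order $2n-1$ at the point where the moments of the distribution have to be evaluated.
\item They depend on $d$ through the fractional parts of the multiples of $d/n$.
\end{enumerate}

We remove the first difficulty in degree one. The generating series of all bundles commutes with a simple element of a quantum torus. This turns the recursion into an inverse spectral problem for a second order $q$-difference equation, whose potential is the generating series of the spaces $M(n,1)$. We solve it by a chain of $2g$ B\"acklund transformations, and obtain a system without signs or poles. For the second difficulty we use a wall-crossing identity, in which only one type of term survives as $n\to\infty$.

\subsection{Main results}
Let $C$ be a nonsingular projective complex curve of genus $g\ge2$. The variety $M(n,d)$ is projective of dimension $m_n=(g-1)n^2+1$. Put
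$$b_i(n,d)=\dim IH^i(M(n,d),\QQ),\qquad P_{n,d}(v)=\sum_i b_i(n,d)\,v^{i-m_n},\qquad B(n,d)=P_{n,d}(1).$$
If $\gcd(n,d)=1$ then $M(n,d)$ is nonsingular and the $b_i(n,d)$ are its ordinary Betti numbers. Let $X_{n,d}$ be the random variable which takes the value $i-m_n$ with probability $b_i(n,d)/B(n,d)$.

Let $S$ be the center of mass of Aldous' integrated super-Brownian excursion (ISE) \cite{Al93}. We use two facts about it, due to Chassaing and Janson \cite{CJ04}. First, $S$ has the law of $\sqrt\zeta\,\mathcal N$, where
$$\zeta=4\iint_{0<s<t<1}\min_{[s,t]}\mathbf e\;ds\,dt,$$
$\mathbf e$ is a normalized Brownian excursion, and $\mathcal N$ is an independent standard Gaussian. In particular, $S$ has an even density $f_S$ which is continuous away from $0$. Second,
\begin{equation}\label{moments}
\EE\,S^{2k}=\frac{4\sqrt\pi\,(2k)!}{2^{9k/2}\,\Gamma\!\left(\frac{5k-1}2\right)}\,a_k,
\end{equation}
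where $a_0=-1/2$ and
\begin{equation}\label{ak}
a_k=2(5k-4)(5k-6)\,a_{k-1}+\sum_{j=1}^{k-1}a_ja_{k-j}\qquad(k\ge1).
\end{equation}
Thus $a_1=1$ and $a_2=49$. Finally, define positive constants by
$$R=\frac{(2g-1)^{2g-1}}{(g-1)^{2g-2}},\qquad K=\frac{g\sqrt{2g-1}}{\sqrt\pi\,(g-1)^{5/2}},\qquad \gamma^2=\frac{2g}3\sqrt{\frac{2g-2}{2g-1}}.$$

Our main theorem is proven in Section \ref{sec:proof}.

\begin{theorem}\label{main}
Fix $g\ge2$ and $d\in\ZZ$, and let $n\to\infty$.
\begin{enumerate}[1.]
\item The sum of the Betti numbers satisfies
$$B(n,d)\sim K\Big(\frac g{g-1}\Big)^{2|d|-2}\,n^{-5/2}R^n.$$
\item The random variables $X_{n,d}/(\gamma n^{5/4})$ converge to $S$ in distribution and with all moments.
\item For every $x_0>0$, uniformly in the integers $j$ with $|j|\ge x_0n^{5/4}$,
$$\gamma n^{5/4}\,\frac{b_{m_n+j}(n,d)}{B(n,d)}-f_S\Big(\frac j{\gamma n^{5/4}}\Big)\longrightarrow0.$$
\end{enumerate}
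\end{theorem}

By \eqref{moments} we have $\EE S^2=\sqrt{\pi/8}$ and $\EE S^4=7/5$. The kurtosis of $S$ is therefore $56/(5\pi)\ne3$, so the Betti numbers are not asymptotically Gaussian under any normalization.

Theorem \ref{main} rests on the following exact result (Proposition \ref{identify} and Corollary \ref{total}).

\begin{theorem}\label{exact}
Define $u_0,\dots,u_{2g}\in T^{1/2}\,\ZZ[v^{\pm1/2}][[T]]$ by $u_0=T^{1/2}$ and
\begin{equation}\label{system}
u_{i+1}(T)=u_i(vT)+u_i(T/v)+u_i(vT)\,u_i(T/v)\,u_{2g-1-i}(T),\qquad 0\le i<2g.
\end{equation}
Then
$$\sum_{n\ge1}\frac{v^n-v^{-n}}{v-v^{-1}}\,P_{n,1}(v)\,T^n=T^{1/2}u_{2g}(T).$$
In particular,
$$B(n,1)=\frac{4^{(g-1)n+1}\,g}{n\,((g-1)n+1)}\binom{(2g-1)n}{n-1}.$$
\end{theorem}

The system \eqref{system} has a unique solution, since it expresses each coefficient of $u_{i+1}$ through the same coefficient of $u_i$ and coefficients of lower powers of $T$.

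We do not treat degrees that grow with $n$, and part 3 of Theorem \ref{main} does not cover the individual Betti numbers with $j=o(n^{5/4})$.

\begin{conv}
We write $q=v^2$, $\{m\}=v^m-v^{-m}$, $[m]=\{m\}/\{1\}$ and $\{m\}!=\{1\}\cdots\{m\}$. Formal computations take place over the field $\KK=\QQ((v^{-1/2}))$ with its $v^{-1}$-adic topology.
\end{conv}

\section{The Harder--Narasimhan recursion as a difference equation}

\subsection{The quantum torus}
Let $Z_n$ be $v^{(g-1)n^2}$ times the Poincar\'e series, in the variable $v^{-1}$, of the stack of all bundles of rank $n$ and degree $d$. Define $Z^{ss}_{n,d}$ in the same way from the stack of semistable bundles. By \cite{AB83}, the series $Z_n$ is independent of $d$, and
\begin{align}
Z_n&=\frac{f_1\cdots f_n}{\{n\}!\,\{n-1\}!},\qquad\text{where } f_j=\big(v^{j-1/2}+v^{1/2-j}\big)^{2g},\label{Zn}\\
Z_n&=\sum q^{\sum_{i<j}(n_id_j-n_jd_i)}\,Z^{ss}_{n_1,d_1}\cdots Z^{ss}_{n_k,d_k}.\label{HN}
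\end{align}
The sum is over all decompositions $(n,d)=\sum(n_i,d_i)$ with $n_i>0$ and $d_1/n_1>\dots>d_k/n_k$.

As in \cite{Re03,MR15}, we write \eqref{HN} in a quantum torus. It has basis $e_{n,d}$, for $n\in\ZZ_{\ge0}$ and $d\in\frac12\ZZ$, and product
$$e_{n,d}\,e_{n',d'}=q^{nd'-n'd}\,e_{n+n',d+d'}.$$
We call $n$ the rank and $d$ the degree of $e_{n,d}$. For $\mu\in\QQ$, define $A_\mu$ and $Q_{n,d}\in\KK$ by
\begin{equation}\label{defQ}
A_\mu=1+\sum_{d/n=\mu}Z^{ss}_{n,d}\,e_{n,d}=\exp\Big(\sum_{d/n=\mu}\frac{Q_{n,d}}{\{1\}}\,e_{n,d}\Big),
\end{equation}
where $n\ge1$ and $d$ are integers. For an interval $I$, let $A_I$ be the product of the $A_\mu$, $\mu\in I$, in decreasing order. Put $A_+=A_{(0,\infty)}$ and $A_-=A_{(-\infty,0]}$. Then \eqref{HN} says that
\begin{equation}\label{factor}
A_+A_-=A:=1+\sum_{n\ge1}Z_n\sum_{d\in\ZZ}e_{n,d}.
\end{equation}
Let $Y=e_{0,1/2}$ and $W=Y+Y^{-1}$.

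\begin{lem}\label{converge}
Consider a product of factors $A_+^{\pm1}$ followed by factors $A_-^{\pm1}$, with copies of $W$ inserted anywhere. Each of its coefficients is an unconditionally convergent sum in $\KK$. In particular, the product may be bracketed in any way.
\end{lem}

\begin{proof}
Expand the inverses as geometric series in $A_\pm-1$, which are finite in each rank. The coefficients of $A_\pm$ in rank $n$ are partial sums of \eqref{HN}, so their degrees in $v$ are bounded. A factor $Y^{\pm1}$ changes the power of $q$ by a bounded amount. It remains to consider a product $e_{n_1,d_1}\cdots e_{n_k,d_k}$ with fixed positive ranks and fixed total degree $d$, where $d_j>0$ for $j\le l$ and $d_j\le0$ for $j>l$.

If $l=0$ or $l=k$, there are finitely many such products. Otherwise the exponent of $q$ is $\sum d_jw_j$, where $w_j=\sum_{i<j}n_i-\sum_{i>j}n_i$. We have $w_{j+1}-w_j\ge2$. So for $w=(w_l+w_{l+1})/2$ the exponent is at most $wd-\sum|d_j|$, and this tends to $-\infty$.
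\end{proof}

\subsection{A three-term operator}
The next argument is the usual dressing argument for the Toda lattice \cite{UT84}. Conjugation by wall-crossing factors also describes the framed BPS states of \cite{GMN13}. We will use the formula
\begin{equation}\label{bracket}
\Big[\frac{Q_{n,d}}{\{1\}}\,e_{n,d},\;e_{m,j}\Big]=[2nj-2md]\,Q_{n,d}\;e_{n+m,d+j}.
\end{equation}

\begin{prop}\label{lax}
There is a series $U(T)=\sum_{n\ge0}V_nT^n$ with $V_0=1$ such that
$$L:=A_+^{-1}WA_+=Y^{-1}+\sum_{n\ge0}V_n\,e_{n,1/2}.$$
Moreover:
\begin{enumerate}[1.]
\item For $n,d\ge1$ and $\mu=d/n$, the coefficient of $e_{n,d-1/2}$ in $A_{(0,\mu]}\,L\,A_{(0,\mu]}^{-1}$ is zero.
\item $V_n=[n]\,Q_{n,1}=[n]\,P_{n,1}$ for $n\ge1$.
\item $\log U=\sum_{n\ge1}[n]\,Q_{n,0}\,T^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Multiplying $\sum_de_{n,d}$ by $W$ on either side gives $(v^n+v^{-n})\sum_de_{n,d+1/2}$. Hence $W$ commutes with $A$. By \eqref{factor} and Lemma \ref{converge},
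$$A_+^{-1}WA_+=A_-WA_-^{-1}.$$
In positive rank, the left side has only degrees $\ge1/2$ and the right side has only degrees $\le1/2$. This gives the form of $L$.

The element in part 1 equals $A_{(\mu,\infty)}^{-1}WA_{(\mu,\infty)}$. Its terms of rank $n$ have degree $j\pm1/2$ for integers $j>d$, which proves part 1.

For $d=1$, part 1 and \eqref{bracket} give $V_n-[n]Q_{n,1}=0$. The stack of semistable bundles of degree one is a $\mathbb G_m$-gerbe over $M(n,1)$, so $Q_{n,1}=\{1\}Z^{ss}_{n,1}=P_{n,1}$ by Poincar\'e duality.

For part 3, identify $e_{n,0}$ with $T^n$, so that $YT=q^{-1}TY$. The degree $1/2$ part of $L=A_-WA_-^{-1}$ reads $U(T/v)\,Y=A_0YA_0^{-1}$. Hence $U(T)=A_0(vT)/A_0(T/v)$, and we take logarithms.
\end{proof}

\subsection{Residues}
Let $\widetilde U=\sum\widetilde V_nT^n\in1+T\KK[[T]]$ be arbitrary. The equation
\begin{equation}\label{wave}
\chi(q^2T)+w\,\widetilde U(T)\,\chi(T)=(1+w)\,\chi(qT)
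\end{equation}
has a unique solution $\chi(T,w)=\sum\chi_n(w)T^n$ with $\chi_0=1$. It is given by
\begin{equation}\label{chirec}
(q^n-1)(q^n-w)\,\chi_n=-w\sum_{k=1}^n\widetilde V_k\,\chi_{n-k}.
\end{equation}
So $\chi_n$ is a rational function whose finite poles are simple and lie among $q,\dots,q^n$. The residue of $\chi$ at $w=q^m$ is divisible by $T^m$, and the quotient solves \eqref{wave} with $w=q^{-m}$. This justifies the following definition.

\begin{defi}\label{defz}
For $m\ge1$, define $z_m(\widetilde U)\in\KK$ by
$$\Res_{w=q^m}\chi(T,w)=z_m(\widetilde U)\,v^mT^m\,\chi(T,q^{-m}).$$
\end{defi}

By \eqref{chirec}, $z_m(\widetilde U)$ is $\widetilde V_m/\{m\}$ plus a polynomial in $\widetilde V_1,\dots,\widetilde V_{m-1}$. Hence the constants $z_m(\widetilde U)$ determine $\widetilde U$.

\begin{prop}\label{residues}
The series $U$ of Proposition \ref{lax} is the unique series with $z_m(U)=Z_m$ for all $m\ge1$.
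\end{prop}

\begin{proof}
Write $A_+^{-1}=\sum\phi_{n,d}\,e_{n,d}$, and put
$$\chi_{n,d}=v^{-n}q^{-nd}\phi_{n,d},\qquad \chi=\sum\chi_{n,d}\,T^nw^d.$$
Take the coefficient of $e_{n,d-1/2}$ in $LA_+^{-1}=A_+^{-1}W$ and multiply it by $q^{-n(d-1)}$. The result is
$$q^{2n}\chi_{n,d}+\sum_{k=0}^nV_k\,\chi_{n-k,d-1}=q^n(\chi_{n,d}+\chi_{n,d-1}),$$
which is \eqref{wave} for $U$.

By Lemma \ref{converge} we have $A_+^{-1}A=A_-$, which has no terms of positive degree. For $d\ge1$ this gives
$$\phi_{n,d}=-\sum_{m=1}^nZ_m\,q^{(n-m)d}\sum_j\phi_{n-m,j}\,q^{-nj}.$$
Summing over $n$ and $d$, we obtain
$$\chi(T,w)=1+\sum_{m\ge1}Z_m\,v^{-m}T^m\,\chi(T,q^{-m})\,\frac w{w-q^m}.$$
Now take the residue at $w=q^m$.
\end{proof}

\section{Description of the degree one series}

Let $u_0,\dots,u_{2g}$ be the solution of \eqref{system}. Put $r_i=u_i$ and $p_i=u_{2g-i}$. For a new variable $x$, define
$$\cL_i(T)=\begin{pmatrix}1&x\,p_i(T)\\-r_i(T)&x\end{pmatrix},\qquad
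\cB_i(T)=\begin{pmatrix}1&x\,p_{i+1}(T/v)\\-r_i(T)&x+1+p_{i+1}(T/v)\,r_i(T)\end{pmatrix}.$$
These are a Lax matrix of Ablowitz--Ladik type \cite{AL75} and a B\"acklund transformation of it.

\begin{lem}\label{zerocurv}
For $0\le i<2g$ we have $\cL_{i+1}(vT)\,\cB_i(T)=\cB_i(qT)\,\cL_i(T)$.
\end{lem}

\begin{proof}
Abbreviate $p^\pm=p_{i+1}(v^{\pm1}T)$, $r=r_i(T)$ and $r'=r_i(qT)$. Both $(1,1)$ entries equal $1-xp^+r$. The $(1,2)$ and $(2,1)$ entries agree because
$$p_i(T)=p^++p^-+p^+p^-r,\qquad r_{i+1}(vT)=r+r'+rr'p^+,$$
and these are two instances of \eqref{system}. The $(2,2)$ entries agree if
$$p^-\big(r-r_{i+1}(vT)\big)=r'\big(p^+-p_i(T)\big).$$
By the preceding identities, both sides equal $-p^-r'(1+rp^+)$.
\end{proof}

\begin{prop}\label{identify}
We have $U=1+T^{1/2}u_{2g}$.
\end{prop}

\begin{proof}
Let $\widetilde U=1+T^{1/2}u_{2g}$, and let $\chi$ and $z_m$ be attached to $\widetilde U$ as in Definition \ref{defz}. By Proposition \ref{residues}, it suffices to show that $z_m=Z_m$.

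\textbf{Step 1:} \emph{(residues of the matrix equations)} For each $i$ there are unique column vectors $F^{(i)}$ and $G^{(i)}$ such that
$$F^{(i)}(qT)=\cL_i(T)F^{(i)}(T),\qquad x\,G^{(i)}(qT)=\cL_i(T)G^{(i)}(T),$$
with $F^{(i)}_1,G^{(i)}_2\in1+T\KK(x)[[T]]$ and $F^{(i)}_2,G^{(i)}_1\in T^{1/2}\KK(x)[[T]]$. Indeed, let $k$ run over $\frac12+\ZZ_{\ge0}$. The coefficients are found recursively, dividing by $q^n-1$ and $q^k-x$ for $F^{(i)}$, and by $x(q^n-1)$ and $xq^k-1$ for $G^{(i)}$.

Thus at $x=q^k$ the vector $F^{(i)}$ has at most a simple pole, and $G^{(i)}$ is regular. The residue of $F^{(i)}$ is divisible by $T^k$, and the quotient satisfies the equation of $G^{(i)}$. So there are constants $\beta^{(i)}_k\in\KK$ with
$$\Res_{x=q^k}F^{(i)}=\beta_k^{(i)}\,T^k\,G^{(i)}\big|_{x=q^k}.$$

\textbf{Step 2:} \emph{(passing from $i$ to $i+1$)} By Lemma \ref{zerocurv} and uniqueness,
$$\cB_i(T)F^{(i)}(T)=F^{(i+1)}(vT),\qquad\cB_i(T)G^{(i)}(T)=(x+1)\,G^{(i+1)}(vT).$$
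Taking residues gives $(q^k+1)\beta^{(i)}_k=v^k\beta_k^{(i+1)}$. Therefore
\begin{equation}\label{betas}
\beta^{(2g)}_{m-1/2}=f_m\,\beta^{(0)}_{m-1/2}\qquad(m\ge1).
\end{equation}

\textbf{Step 3:} \emph{(the two ends of the chain)} For $i=2g$ we have $p_i=T^{1/2}$ and $1+p_ir_i=\widetilde U$. Eliminating $F_2$ gives
$$F_1(q^2T)+vx\,\widetilde U(T)F_1(T)=(1+vx)F_1(qT).$$
The same equation holds for $G_1$, with an extra factor $x$ for each shift by $q$. Comparing with \eqref{wave} and matching the lowest terms, we find
$$F^{(2g)}_1=\chi(T,vx),\qquad G^{(2g)}_1=\frac{x\,T^{1/2}}{vx-1}\,\chi\Big(T,\frac1{vx}\Big).$$
It follows that $\beta^{(2g)}_{m-1/2}=\{m\}z_m$.

For $i=0$ we have $r_i=T^{1/2}$, and again $1+p_ir_i=\widetilde U$. Eliminating $F_1$ gives
$$F_2(q^2T)+vx\,\widetilde U(T)F_2(T)=(x+v)F_2(qT).$$
In the same way we find
$$F_2^{(0)}=\frac{T^{1/2}}{x-v}\,\chi\Big(T,\frac xv\Big),\qquad G_2^{(0)}=\chi\Big(T,\frac vx\Big).$$
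It follows that $\beta^{(0)}_{1/2}=1$, and that $\beta^{(0)}_{m+1/2}=z_m/\{m\}$ for $m\ge1$.

Now \eqref{betas} reads $\{1\}z_1=f_1$ and $\{m+1\}\{m\}z_{m+1}=f_{m+1}z_m$. By \eqref{Zn} we conclude that $z_m=Z_m$.
\end{proof}

Together with part 2 of Proposition \ref{lax}, this proves the first formula of Theorem \ref{exact}. From now on let $N=2g-1$, and let $\Lambda=\Lambda(T)$ be the power series solution of
\begin{equation}\label{Lambda}
\Lambda=2+T\Lambda^N.
\end{equation}

\begin{cor}\label{total}
At $v=1$ we have $u_i=T^{1/2}\Lambda^i$ and $U=(\Lambda-1)^2$. The formula for $B(n,1)$ in Theorem \ref{exact} holds.
\end{cor}

\begin{proof}
By \eqref{Lambda}, the series $T^{1/2}\Lambda^i$ solve \eqref{system} at $v=1$. Hence $U=1+T\Lambda^{N+1}=(\Lambda-1)^2$. Lagrange inversion, applied to $\Lambda-2$, gives
$$nB(n,1)=V_n(1)=\frac{4^{(g-1)n+1}}n\left(\binom{Nn}{n-1}+2\binom{Nn}{n-2}\right).$$
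The expression in parentheses equals $\frac{gn}{(g-1)n+1}\binom{Nn}{n-1}$.
\end{proof}

\begin{rmk}
The coefficient of $T^2$ in Theorem \ref{exact} gives $P_{2,1}=f_1(f_2-f_1)/(\{1\}\{2\})$, the classical rank two formula. For $g=2$ and $n=2,3$ we get $B(n,1)=16\cdot8$ and $16\cdot96$, where the factor $16$ comes from the Jacobian.
\end{rmk}

\begin{rmk}
Iterating \eqref{system} writes $[n]P_{n,1}$ as a sum over trees with $2n-1$ leaves. The vertices carry integer labels, which change by at most one along each edge, and the exponent of $v$ is half the sum of the labels of the leaves. The ISE describes the labels of large random trees, so this explains the appearance of its center of mass. The proof below uses moments instead.
\end{rmk}

\section{Singularities of the moment series}

Put $v=e^\eps$ and $D=T\,d/dT$, so that $u(v^{\pm1}T)=e^{\pm\eps D}u(T)$. The system \eqref{system} is invariant under $v\mapsto v^{-1}$, so we can write
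$$u_i=\sum_{k\ge0}\eps^{2k}u_{i,k}(T),\qquad \xi_{i,k}=u_{i,k}/u_{i,0}.$$

We first recall the behavior of $\Lambda$. The function $T=(\Lambda-2)/\Lambda^N$ has the critical point $\Lambda_c=N/(g-1)$, with critical value $1/R$. By \cite[Theorem VI.6]{FS09}, $\Lambda$ is analytic in a $\Delta$-domain at $1/R$. This is a disc of radius greater than $1/R$, from which an acute sector with vertex $1/R$ has been removed. Near $1/R$, the function $\Lambda$ is a convergent power series in $\delta=(1-RT)^{1/2}$:
\begin{equation}\label{Lexp}
\Lambda=\Lambda_c\big(1-c\,\delta+O(\delta^2)\big),\qquad c=\big(N(g-1)\big)^{-1/2}.
\end{equation}
The value of $c$ comes from $d^2\log T/d(\log\Lambda)^2=-N(N-1)$ at $\Lambda_c$.

All coefficients of $\Lambda$ are positive. Hence $|\Lambda-2|<\Lambda_c-2\le1$ for $|T|\le1/R$, $T\ne1/R$. After shrinking the $\Delta$-domain, we may therefore assume that $\Lambda\notin\{0,1,\Lambda_c\}$ on it.

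Define
$$c_k=2c\,\theta^ka_k,\qquad\theta=\frac g{24Nc}=2^{-9/2}\gamma^2.$$
Then $c_0=-c$, and \eqref{ak} becomes
\begin{equation}\label{ck}
2c\,c_k=\frac g{6N}(5k-4)(5k-6)\,c_{k-1}+\sum_{j=1}^{k-1}c_jc_{k-j}.
\end{equation}

\begin{prop}\label{singular}
For $k\ge1$ and $0\le i\le2g$, the series $\xi_{i,k}$ is a rational function of $\Lambda$ whose finite poles lie in $\{0,1,\Lambda_c\}$. Near $T=1/R$,
$$\xi_{i,k}=i\,c_k\,\delta^{1-5k}+O(\delta^{2-5k}).$$
\end{prop}

\begin{proof}
We use induction on $k$. Write $\xi_i=\xi_{i,k}$ and $s=1-2/\Lambda$. The coefficient of $\eps^{2k}$ in \eqref{system}, divided by $u_{i+1,0}$, has the form
\begin{equation}\label{linear}
\xi_{i+1}-\xi_i=s\,(\xi_i+\xi_{N-i})+\eta_i\quad(0\le i\le N),\qquad\xi_0=0.
\end{equation}
Here $\eta_i$ involves only the $u_{j,l}$ with $l<k$ and their derivatives.

\textbf{Step 1:} \emph{(solving the linear system)} Let $w_i=\xi_{i+1}-\xi_i$. Then $w_{N-i}-\eta_{N-i}=w_i-\eta_i$. Subtracting two consecutive equations \eqref{linear} therefore gives
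\begin{equation}\label{diff}
(1+s)(w_i-w_{i-1})=(1+s)\eta_i-s\,\eta_{N-i}-\eta_{i-1}\qquad(1\le i\le N).
\end{equation}
Summing \eqref{linear} with the weights $N-i$ gives
\begin{equation}\label{sum}
(1-Ns)\sum_{i=1}^N\xi_i=\sum_{i=0}^N(N-i)\,\eta_i.
\end{equation}
Equations \eqref{diff} and \eqref{sum} determine the $\xi_i$, and the only denominators which they introduce are
$$1+s=\frac{2(\Lambda-1)}\Lambda,\qquad1-Ns=(N-1)\frac{\Lambda_c-\Lambda}\Lambda=(N-1)\,c\,\delta+O(\delta^2).$$
Since $D\Lambda=\Lambda(\Lambda-2)/\big((N-1)(\Lambda_c-\Lambda)\big)$, the first assertion follows. In particular, all our functions are meromorphic in $\delta$, and their expansions may be differentiated.

\textbf{Step 2:} \emph{(the leading part of $\eta_i$)} The function $u_{i+1,0}\,\eta_i$ is a linear combination of products of one or three factors $D^ju_{i',l}$. Call such a factor nontrivial if $(j,l)\ne(0,0)$. By induction and \eqref{Lexp}, a nontrivial factor is $O(\delta^{1-5l-2j})$.

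Suppose that a product has $m$ nontrivial factors and $2h$ derivatives in total. The indices $l$ then add up to $k-h$, so the product is $O(\delta^{m+h-5k})$. The terms with $(m,h)=(1,0)$ are the linear terms already displayed in \eqref{linear}. Hence $\eta_i=O(\delta^{2-5k})$, and only the cases $(m,h)=(1,1)$ and $(2,0)$ contribute to the leading order:
$$\eta_i=\frac{\Lambda-1}\Lambda\cdot\frac{D^2u_{i,k-1}}{u_{i,0}}+s\sum_{j=1}^{k-1}\xi_{i,j}\,\big(\xi_{i,k-j}+2\xi_{N-i,k-j}\big)+O(\delta^{3-5k}).$$
At $\Lambda_c$ we have $(\Lambda-1)/\Lambda=g/N$ and $s=1/N$. Also $D^2\delta^a=\frac14a(a-2)\delta^{a-4}+O(\delta^{a-2})$. By the induction hypothesis, or by \eqref{Lexp} if $k=1$, the coefficient of $\delta^{2-5k}$ in $\eta_i$ is
$$\frac{g\,i}{4N}(5k-4)(5k-6)\,c_{k-1}+\frac{i(2N-i)}N\sum_{j=1}^{k-1}c_jc_{k-j}.$$

\textbf{Step 3:} \emph{(the leading part of $\xi_i$)} We have
$$\sum_{i=0}^N(N-i)\,i=\frac{N(N^2-1)}6,\qquad\sum_{i=0}^N(N-i)\,i\,(2N-i)=\frac{N^2(N^2-1)}4.$$
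By Step 2 and \eqref{ck}, the right side of \eqref{sum} is thus
$$\tfrac12N(N^2-1)\,c\,c_k\,\delta^{2-5k}+O(\delta^{3-5k}).$$
Dividing by $1-Ns$, we get
$$\sum_{i=1}^N\xi_i=\tfrac12N(N+1)\,c_k\,\delta^{1-5k}+O(\delta^{2-5k}).$$
On the other hand, \eqref{diff} shows that $\xi_i=i\,\xi_1+O(\delta^{2-5k})$ for $i\le N+1$. The proposition follows.
\end{proof}

\begin{defi}
Let $\mathsf M(\eps)=\sum_k\EE(S^{2k})\,(\gamma\eps)^{2k}/(2k)!$. A sequence $H_n(v)$ of functions holomorphic at $v=1$ has \emph{amplitude} $\alpha$ if
$$n^{5/2}R^{-n}\,H_n\big(e^{\eps/n^{5/4}}\big)\longrightarrow\alpha\,\mathsf M(\eps)$$
coefficientwise in $\eps$.
\end{defi}

To estimate such limits we fix a truncation order $k_0$. If $H(e^\eps)=\sum h_k\eps^k$, we put
$$\|H\|_n=\sum_{k\le k_0}|h_k|\,n^{-5k/4}.$$
This seminorm is submultiplicative and nonincreasing in $n$. Up to sign, $[j]$ is a sum of $|j|$ monomials $v^a$ with $|a|<|j|$. Hence
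\begin{equation}\label{qint}
\big\|[j]-j\big\|_n=o(n)\qquad\text{uniformly for } j=O(n).
\end{equation}
We write $U_c=(\Lambda_c-1)^2=(g/(g-1))^2$. By Corollary \ref{total},
\begin{equation}\label{Uc}
\sum_{m\ge0}V_m(1)\,R^{-m}=U_c.
\end{equation}

\begin{cor}\label{deg01}
The sequence $Q_{n,1}$ has amplitude $K$, and the sequence $Q_{n,0}$ has amplitude $K/U_c$.
\end{cor}

\begin{proof}
Write $U=\sum\eps^{2k}U^{(k)}(T)$. Then $U^{(0)}=1+T\Lambda^{2g}$, and $U^{(k)}=T\Lambda^{2g}\xi_{2g,k}$ for $k\ge1$. By \eqref{Lexp} and Proposition \ref{singular}, each $U^{(k)}$ is analytic in a $\Delta$-domain, with leading singular term
$$2g\,(U_c-1)\,c_k\,\delta^{1-5k}.$$
The transfer theorem \cite[Theorem VI.4]{FS09} shows that the coefficient of $\eps^{2k}$ in $V_n$ is asymptotic to
$$\frac{2g\,(U_c-1)\,c_k}{\Gamma\!\left(\frac{5k-1}2\right)}\,n^{(5k-3)/2}R^n=K\,\frac{\gamma^{2k}\,\EE S^{2k}}{(2k)!}\,n^{(5k-3)/2}R^n.$$
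The equality uses \eqref{moments} and $K=g(U_c-1)c/\sqrt\pi$. The first claim now follows from \eqref{qint} and part 2 of Proposition \ref{lax}.

The function $U^{(0)}=(\Lambda-1)^2$ has no zeros in the $\Delta$-domain. For $k\ge1$, the coefficient of $\eps^{2k}$ in $\log U$ is $U^{(k)}/U^{(0)}+O(\delta^{2-5k})$. So for every $k\ge0$, passing from $U$ to $\log U$ divides the leading singular term by $U_c$. The second claim follows from part 3 of Proposition \ref{lax}.
\end{proof}

\section{The Mozgovoy--Reineke formula and proof of Theorem \ref{main}}\label{sec:proof}

In our normalization, the relation between the series \eqref{defQ} and intersection cohomology is as follows.

\begin{prop}[Mozgovoy--Reineke \cite{MR15}]\label{MR}
For $g\ge2$, $n\ge1$ and $d\in\ZZ$,
$$Q_{n,d}(v)=\sum_{k\mid\gcd(n,d)}\frac{(-1)^{k-1}}{k\,[k]}\,P_{n/k,\,d/k}\big((-1)^{k-1}v^k\big).$$
\end{prop}

In particular, $Q_{n,d}$ is a rational function which is regular at $v=1$.

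\begin{prop}\label{alld}
For every fixed $d\ge0$, the sequence $Q_{n,d}$ has amplitude $K\,U_c^{\,d-1}$.
\end{prop}

\begin{proof}
The cases $d=0,1$ are Corollary \ref{deg01}. Let $d\ge2$ and use induction on $d$. We know that
\begin{equation}\label{bounds}
\|V_m\|_n=O\big((m+1)^{-3/2}R^m\big),\qquad\|Q_{m,d'}\|_n=O\big(m^{-5/2}R^m\big)
\end{equation}
for $m\le n$ and $1\le d'<d$.

Expand the conjugation in part 1 of Proposition \ref{lax} by means of \eqref{defQ} and \eqref{bracket}. Each term is an iterated commutator of elements $Q_{n_i,d_i}e_{n_i,d_i}/\{1\}$, $1\le i\le j$, with either $Y^{-1}$ or one of the $V_me_{m,1/2}$. Its numerical coefficient is at most $1$. The slopes satisfy $0<d_i/n_i\le d/n$, so $d_i\ge1$ and $n_i\ge n/d$. Since the total degree is $d-\frac12$, we have $1\le j\le d$. Separating the terms with $j=1$, we obtain
\begin{equation}\label{wall}
[n]\,Q_{n,d}=\sum_{0\le m\le n/d}[\,n-(2d-1)m\,]\;V_m\,Q_{n-m,d-1}+E_n,
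\end{equation}
where $E_n$ is the sum of the terms with $j\ge2$.

In each term of $E_n$ all the $d_i$ are less than $d$, and each commutator contributes a quantum integer of size $O(n)$. By \eqref{qint} and \eqref{bounds}, the seminorm of the term is
$$O\big((m+1)^{-3/2}\,n^{-3j/2}R^n\big),$$
where we take $m=0$ in the case of $Y^{-1}$. For given $m$ and $j$ there are $O(n^{j-1})$ terms. Therefore $\|E_n\|_n=O(n^{-2}R^n)$.

Now multiply \eqref{wall} by $n^{3/2}R^{-n}$ and put $v=e^{\eps/n^{5/4}}$. The contribution of $E_n$ tends to zero. Since $n-m\ge n/2$, the $m$-th summand has seminorm $O((m+1)^{-3/2})$, uniformly in $n$. For fixed $m$ it converges to $V_m(1)R^{-m}\,K\,U_c^{\,d-2}\,\mathsf M(\eps)$. The result follows from dominated convergence, \eqref{Uc} and \eqref{qint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Dualizing bundles identifies $M(n,-d)$ with $M(n,d)$, so we may assume $d\ge0$.

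We first pass from $Q_{n,d}$ to $P_{n,d}$. By Propositions \ref{MR} and \ref{alld}, there is a constant $C_0$ such that
$$B(n,d')\le C_0R^n+\sum_{k\mid\gcd(n,d'),\;k\ge2}k^{-2}B(n/k,d'/k)\qquad(0\le d'\le d).$$
Since $\sum_{k\ge2}k^{-2}<2/3$, induction on $n$ gives $B(n,d')\le3C_0R^n$. The polynomial $P_{m,d'}$ has nonnegative coefficients and exponents of size $O(m^2)$. So the terms with $k\ge2$ in Proposition \ref{MR} have total seminorm $O(n^{2k_0}R^{n/2})$. As $R>1$, they are negligible, and $P_{n,d}$ has amplitude $K\,U_c^{\,d-1}$.

We have $P_{n,d}(e^\eps)=B(n,d)\,\EE\,e^{\eps X_{n,d}}$. The constant term in $\eps$ gives part 1, and the other terms give the convergence of all moments in part 2. By \eqref{ak}, the numbers $a_k'=a_k/k!^2$ satisfy
$$a'_k\le50\,a'_{k-1}+\sum_{j=1}^{k-1}a'_ja'_{k-j}\qquad(k\ge2),$$
so they grow at most exponentially. By \eqref{moments}, the series $\mathsf M$ is then entire, and $S$ is determined by its moments. This proves part 2.

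For part 3, let $M_0$ be the moduli space with fixed determinant, and let $J$ be the group of $n$-torsion points of $\Jac C$. Then $M(n,d)=(\Jac C\times M_0)/J$, and hence
$$IH^*(M(n,d))\cong H^*(\Jac C)\otimes IH^*(M_0)^J.$$
By the hard Lefschetz theorem for $M_0/J$, the polynomial $P_{n,d}$ is a nonnegative combination of the polynomials $(v^{1/2}+v^{-1/2})^{2g}[m]$ with $m\ge1$. Each of these has a symmetric unimodal sequence of coefficients. So $b_{m_n+j}(n,d)$ is an even function of $j$, and it is nonincreasing for $j\ge0$.

Put $\sigma_n=\gamma n^{5/4}$, and consider the nonincreasing functions
$$h_n(x)=\sigma_n\,b_{m_n+\lfloor\sigma_nx\rfloor}(n,d)/B(n,d),\qquad x>0.$$
By part 2, the integral of $h_n$ over any interval converges to that of $f_S$. For $0<t<x$, the value $h_n(x)$ lies between the averages of $h_n$ over $[x,x+t]$ and $[x-t,x]$. Since $f_S$ is continuous at $x$, it follows that $h_n(x)\to f_S(x)$. The functions $h_n$ are monotone, and their limit is continuous and tends to zero at infinity. The convergence is therefore uniform on every half-line $x\ge x_1>0$, which proves part 3.
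\end{proof}

\begin{rmk}
If $\gcd(n,d)=1$, the group $J$ acts trivially on $H^*(M_0)$ by \cite{HN75}. So parts 1 and 2 of Theorem \ref{main} also hold for the moduli spaces with fixed determinant, along the ranks prime to $d$, with $K$ replaced by $4^{-g}K$.
\end{rmk}

\end{document}
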